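\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem,fullpage}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\id}{\mathrm{id}}
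\newcommand{\pr}{\mathrm{pr}}
\newcommand{\ev}{\mathrm{ev}}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\init}{in}
\DeclareMathOperator{\Ind}{Ind}

\title{Zariski's multiplicity conjecture for symplectic homeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Zariski asked whether an ambient homeomorphism between two hypersurface germs must preserve the multiplicity, and Arnold asked the same about the corank. Counterexamples to both statements have recently been announced. We prove that both statements are true for homeomorphisms that are uniform limits of symplectic embeddings. This holds in every dimension, with no condition on the singular locus and no differentiability of the homeomorphism. It extends McLean's theorem on the multiplicity of isolated singularities with contactomorphic embedded links. The proof uses families of small Lagrangian tori to carry holomorphic discs across the homeomorphism, and does not need Floer cohomology or resolution of singularities.
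\end{abstract}

\maketitle

\section{Introduction}

Let $f:(\CC^n,0)\to(\CC,0)$, $n\geq 2$, be a reduced holomorphic germ with zero set $V(f)$. Its restricted contact loci $\X_k(f)$ consist of the $k$-jets $\gamma$ through the origin with $f(\gamma(t))\equiv t^k \pmod{t^{k+1}}$, see \cite{DL02}. The smallest $k$ for which $\X_k(f)$ is nonempty is the multiplicity $m=\mult f$. If $\init(f)$ denotes the initial form of $f$, then
\[
\X_m(f)\cong F_f\times \CC^{n(m-1)},\qquad F_f=\{v\in\CC^n \mid \init(f)(v)=1\}.
\]

These spaces are defined by the complex structure, and a basic problem is to find out how much of that structure they really depend on. The arc-Floer conjecture \cite[Conj.~1.5]{BFLN22}, studied for semihomogeneous singularities by de Lorenzo Poza and Huang \cite{dLH25}, proposes that for isolated singularities their cohomology depends only on smooth symplectic data. The older questions of Zariski and Arnold concern arbitrary singularities and maps that are merely continuous. In this paper we answer those two questions in $C^0$ symplectic topology.

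\subsection{Zariski's multiplicity conjecture}

Zariski \cite{Zar71} asked whether $\mult f=\mult g$ whenever a germ of homeomorphism of $(\CC^n,0)$ sends $V(f)$ onto $V(g)$. Two recent preprints \cite{OAI26a,OAI26b} give counterexamples with isolated singularities, one of them in $\CC^4$. Some hypothesis on the homeomorphism is therefore needed.

Gau and Lipman \cite{GL83} showed that it is enough for the homeomorphism and its inverse to be differentiable at the origin. This is a strong hypothesis, since it already distinguishes most configurations of four lines in $\CC^2$. McLean \cite[Thm.~1.1]{McL19} proved, using Floer cohomology, that two \emph{isolated} singularities have the same multiplicity if a \emph{smooth} contactomorphism of the sphere matches their links. Building on his work, Fern\'andez de Bobadilla and Pe{\l}ka \cite{FP24} proved that $\mu$-constant families are equimultiple.

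Here we remove both the isolatedness and the smoothness from McLean's statement about the multiplicity. Following Buhovsky and Opshtein \cite{BO16}, a homeomorphism between open subsets of $\CC^n$ is called \emph{symplectic} if it is the limit, uniformly on compact sets, of symplectic embeddings defined on an exhausting sequence of open subsets. These maps are closed under restriction, composition and inversion. We also allow a small exceptional set.

\begin{definition}\label{def:equivalence}
Two reduced germs $f,g$ are \emph{$C^0$-symplectically equivalent} if there are a germ of homeomorphism $\varphi:(\CC^n,0)\to(\CC^n,0)$ with $\varphi(V(f))=V(g)$, and analytic germs $Z\subset V(f)$ and $Z'=\varphi(Z)$ of codimension at least two in $\CC^n$, such that $\varphi$ is a symplectic homeomorphism between the complements of $Z$ and $Z'$. The set $Z$ may be empty.
\end{definition}

\begin{mainthm}\label{thm:A}
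Two $C^0$-symplectically equivalent germs have the same multiplicity. In particular, Zariski's conjecture holds for symplectic homeomorphisms.
\end{mainthm}

The equivalence relation is a coarse one. It holds between analytically equivalent germs and between the members of a Whitney equisingular family (Corollary~\ref{cor:whitney}), and also under McLean's hypothesis (Proposition~\ref{prop:links}). Thus Theorem~\ref{thm:A} contains both McLean's result on the multiplicity and the hypersurface case of Hironaka's equimultiplicity theorem \cite{Hir69}. It also shows that the homeomorphisms in \cite{OAI26a,OAI26b} cannot be chosen symplectic. The analogous statement in higher codimension is false (Example~\ref{ex:cusp}).

The closest result in $C^0$ symplectic topology concerns smooth submanifolds. Buhovsky and Opshtein \cite{BO16} proved that a symplectic homeomorphism can squeeze a symplectic submanifold of real codimension four, but not one of real codimension two. The use of Gromov's holomorphic discs \cite{Gro85} to prove rigidity under uniform limits is older, see for example \cite{LS94}.

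The proof of Theorem~\ref{thm:A} goes as follows. To show that $\mult g\leq m$, it is enough to find a holomorphic disc through the origin along whose boundary $g$ has no zeros and winds at most $m$ times. After adding one variable, we flatten $V(f)$ towards a hyperplane by a Hamiltonian isotopy with bounded speed. The flattened hypersurface is encircled by a family of very small Clifford tori, each of which links it $m$ times. A good smooth approximation of $\varphi$ sends these to Lagrangian tori that miss $V(g)$. The new tori bound holomorphic discs of very small area. Such discs stay close to the tori, so we can pull them back by $\varphi$ itself, and a degree argument shows that one of them passes through the origin.

\subsection{The first contact locus}

Budur, Fern\'andez de Bobadilla, L\^e and Nguyen \cite[Conj.~1.7]{BFLN22} conjectured that the embedded topology determines the homotopy type of $F_f$. When $m=2$, the space $F_f$ is homotopy equivalent to $S^{r-1}$, where $r$ is the rank of the Hessian. The conjecture therefore includes Arnold's problem on the topological invariance of the corank $n-r$ \cite[1975-14]{Arn04}, and it fails for the examples in \cite{OAI26a}. On the positive side, the corank is a bi-Lipschitz invariant \cite{FJS25} and its parity is a topological invariant \cite{Sam26}. For isolated singularities, the homology of $F_f$ is determined by the embedded contact link \cite{McL19}, \cite[Prop.~1.6]{BFLN22}.

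Our discs can be constructed in families, and this gives information about $F_f$. The group $\mu_m$ of $m$-th roots of unity acts freely on $F_f$, with quotient the complement $M_f\subset\PP^{n-1}$ of the projectivized tangent cone. For a commutative ring $\Lambda$, the \emph{Fadell--Husseini index} \cite{FH88} of this action is the ideal
\[
\Ind(f;\Lambda)=\ker\big(H^\bullet(B\mu_m;\Lambda)\to H^\bullet(M_f;\Lambda)\big).
\]

\begin{mainthm}\label{thm:B}
Let $f$ and $g$ be $C^0$-symplectically equivalent germs of multiplicity $m\geq2$. Then $\Ind(f;\Lambda)=\Ind(g;\Lambda)$ for every $\Lambda$. In particular:
\begin{enumerate}[label=(\roman*)]
\item the contact loci $\X_m(f)$ and $\X_m(g)$ have the same number of connected components;
\item $f$ and $g$ have the same corank.
\end{enumerate}
\end{mainthm}

Theorem~\ref{thm:A} is proved in \S\ref{subsec:origin} and Theorem~\ref{thm:B} in Section~\ref{sec:first}. We do not prove that the log canonical threshold, or the full cohomology of the contact loci, is a $C^0$-symplectic invariant.

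\section{Hamiltonian isotopies of singular sets}\label{sec:isotopy}

In this section we show that an equisingular family of complex analytic sets can be followed by a continuous Hamiltonian flow whose speed is comparable to that of the family. For families of smooth submanifolds the existence of such a flow is well known, see for example \cite{ACL23}. For singular sets we adapt Verdier's construction of rugose vector fields \cite{Ver76}.

\subsection{Preliminaries}

Let $\omega$ be the standard symplectic form on $\CC^N$, and let $\lambda$ be its contraction with the radial field $z/2$. The Hamiltonian field of a function $h$ is defined by $\iota_{X_h}\omega=dh$, so that $|X_h|=|dh|$.

Let $T$ be a smooth manifold, let $I\subset\RR$ be an open interval with coordinate $s$, and let $M\subset\CC^N\times T\times I$ be open. The $\CC^N$ direction is called \emph{vertical}. For a function $h$ on $M$, we write $dh$ and $X_h$ for its vertical differential and its vertical Hamiltonian field. We measure distances by embedding $T$ in a Euclidean space.

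\begin{definition}
A \emph{regular family} in $M$ is a chain of closed sets $\varnothing=A_{-1}\subset A_0\subset\dots\subset A_{N-1}=A$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item Each \emph{stratum} $S_k=A_k\setminus A_{k-1}$ is a smooth submanifold, and $S_k\to T\times I$ is a submersion whose fibers are complex submanifolds of dimension $k$.
\item Verdier's condition (w) holds: if $j<k$, then near any point of $S_j$ there is a constant $c$ such that
\[
\dist(\xi,T_qS_k)\leq c\,|\xi|\,|q-p|\qquad\text{for all } p\in S_j,\ q\in S_k,\ \xi\in T_pS_j .
\]
\end{enumerate}
\end{definition}

Condition (w) is preserved by diffeomorphisms and by products with a manifold. Every complex analytic Whitney stratification satisfies it \cite[Ch.~V]{Tei82}. Hence the images of a Whitney stratified complex analytic set under a smooth family of biholomorphisms form a regular family.

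\subsection{Extending normal vector fields}

\begin{lemma}\label{lem:extension}
Let $S\subset M$ be a closed submanifold that is submersive over $T\times I$ with complex fibers. For $q\in S$, let $\mathcal N_q\subset\CC^N$ be the orthogonal complement of the tangent space to the fiber. Let $\nu$ be a smooth section of $\mathcal N$, and let $\varepsilon:S\to(0,\infty)$ be continuous. Then there is a smooth function $\kappa$ on $M$ such that:
\begin{enumerate}[label=(\roman*)]
\item $\kappa=0$ and $X_\kappa=\nu$ along $S$;
\item each point $z$ in the support of $\kappa$ has the form $q+w$, with $q\in S$, $w\in\mathcal N_q$ and
\[
|w|\leq\varepsilon(q),\qquad |\kappa(z)|\leq\varepsilon(q),\qquad |X_\kappa(z)|\leq 3|\nu(q)|+\varepsilon(q).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $\chi:\RR\to[0,1]$ smooth, equal to $1$ near $0$ and to $0$ near $[1,\infty)$, with $|\chi'|\leq2$. For a small enough smooth function $\delta:S\to(0,\infty)$, the map $(q,w)\mapsto q+w$ identifies $\{|w|\leq\delta(q)\}\subset\mathcal N$ with a closed tubular neighborhood of $S$. On it, set
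\[
\kappa(q+w)=\chi\big(|w|/\delta(q)\big)\,\omega(\nu(q),w),
\]
and extend by zero. The fibers of $S$ are complex, so their tangent spaces are $\omega$-orthogonal to $\mathcal N$. This gives (i).

Regard $q$ and $w$ as functions on the tubular neighborhood. Since $|w|\leq\delta$, we have
\[
|d\kappa|\leq 3|\nu|\,\|dw\|+\big(\delta\,\|D\nu\|+2|\nu|\,\|D\delta\|\big)\|dq\|.
\]
Along $S$ the maps $dq$ and $dw$ are orthogonal projections. So (ii) holds once $\delta$ and $\|D\delta\|$ are smaller than a suitable positive continuous function on $S$. To arrange this, take $\delta=\sum\delta_i\rho_i$, where $(\rho_i)$ is a locally finite partition of unity with compact supports and the constants $\delta_i>0$ are small.
\end{proof}

\subsection{An isotopy lemma with bounded speed}

\begin{proposition}\label{prop:isotopy}
Let $A\subset M$ be a regular family. There is a continuous function $h$ on $M$, with continuous vertical differential, that has the following properties.
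\begin{enumerate}[label=(\roman*)]
\item The field $\xi=\partial_s+X_h$ has unique integral curves. Its local flow is continuous and preserves $M\setminus A$ and every stratum.
\item On compact subsets of its domain, this flow is a uniform limit of flows of fields $\partial_s+X_{h'}$ with $h'$ smooth. In particular, it acts on the vertical fibers by symplectic homeomorphisms.
\item Suppose that for some $b>0$, every tangent space of every stratum contains a vector $\partial_s+\zeta$ with $\zeta$ vertical and $|\zeta|\leq b$. Then $h$ can be chosen with $|X_h|\leq 4^{N+1}b$.
\end{enumerate}
If a finite group acts on $T$, acts unitarily on $\CC^N$, and preserves $M$ and the strata, then $h$ and its approximations can be chosen invariant.
\end{proposition}

\begin{proof}
Starting from $h_{-1}=0$, we construct continuous functions $h_k$, with continuous vertical differential and smooth off $A_{k-1}$, such that $\xi_k=\partial_s+X_{h_k}$ has the following property for every $j\leq k$: it restricts to a smooth tangent field on $S_j$, and near any point of $S_j$ there is a constant $c$ with
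\begin{equation}\label{eq:rugose}
|\xi_k(z)-\xi_k(p)|\leq c\,|z-p|\qquad\text{for } p\in S_j,\ z\in M.
\end{equation}

Suppose that $h_{k-1}$ is given. For $q\in S_k$ we have $T_qM=T_qS_k\oplus\mathcal N_q$. So there is a unique smooth section $\nu$ of $\mathcal N$ such that $\xi_{k-1}+\nu$ is tangent to $S_k$. We claim that near a point $p_0\in S_j$ with $j<k$,
\begin{equation}\label{eq:nu}
|\nu(q)|=O(|q-p|)\qquad\text{for } p\in S_j,\ q\in S_k.
\end{equation}
Indeed, \eqref{eq:rugose} and (w) give $\dist(\xi_{k-1}(q),T_qS_k)=O(|q-p|)$. It remains to bound the projection onto $\mathcal N_q$ along $T_qS_k$. Fix vectors in $T_{p_0}S_j$ that map to a basis of the tangent space of $T\times I$. By (w), the space $T_qS_k$ contains vectors close to these when $q$ is close to $p_0$. Any unit vector can thus be made vertical by subtracting a bounded element of $T_qS_k$, and on vertical vectors the projection is orthogonal. This proves \eqref{eq:nu}.

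Apply Lemma~\ref{lem:extension} to $S_k\subset M\setminus A_{k-1}$, with $\varepsilon(q)\leq\min\{r(q)/2,\,r(q)^2\}$, where $r(q)=\dist(q,A_{k-1})$. If $z=q+w$ lies in the support of $\kappa$ and $p\in A_{k-1}$, then $|q-p|\leq2|z-p|$. Together with \eqref{eq:nu}, this gives
\[
\kappa(z)=O(|z-p|^2),\qquad X_\kappa(z)=O(|z-p|)
\]
for $p\in S_j$ and $z$ near $p_0$. Hence $\kappa$ and $X_\kappa$ extend continuously by zero over $A_{k-1}$, and $h_k=h_{k-1}+\kappa$ satisfies \eqref{eq:rugose} for $j<k$. For $j=k$ the inequality holds because $h_k$ is smooth near $S_k$. This completes the induction, and we put $h=h_{N-1}$.

In the situation of (iii), take also $\varepsilon\leq b$, and let $b_k=\sup|X_{h_k}|$. The vector $\nu(q)$ is the orthogonal projection of $\zeta-X_{h_{k-1}}(q)$ to $\mathcal N_q$. Therefore
\[
b_k\leq b_{k-1}+3(b+b_{k-1})+b=4(b_{k-1}+b),
\]
and $b_{N-1}\leq(4+\dots+4^N)b\leq4^{N+1}b$.

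For (i), integral curves exist by Peano's theorem. Suppose that an integral curve $\gamma$ meets $S_j$ at some time, and let $\gamma'$ be the integral curve of the smooth field $\xi|_{S_j}$ through the same point. By \eqref{eq:rugose} and Gronwall's inequality, $\gamma=\gamma'$ near that time. So the set of times that $\gamma$ spends in a given stratum is open, and the same holds for $M\setminus A$. It follows that $\gamma$ stays in one of these manifolds. There $\xi$ is smooth, so $\gamma$ is unique.

For a continuous field with unique integral curves, the flow has an open domain and depends continuously on the initial point and on the field, for the topology of locally uniform convergence \cite[Ch.~II, Thm.~3.2]{Har64}. This finishes (i), and (ii) follows by mollifying $h$. Finally, tangency to the strata, \eqref{eq:rugose} and the bound in (iii) all survive averaging over a finite group.
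\end{proof}

The following consequence is not needed for the main theorems, but it describes their scope.

\begin{corollary}\label{cor:whitney}
Two analytic germs in $(\CC^n,0)$ are related by a germ of symplectic homeomorphism in each of the following cases.
\begin{enumerate}[label=(\roman*)]
\item They are related by a germ of biholomorphism.
\item They are fibers of an analytic set in $\CC^n\times\Delta$, with $\Delta$ a disc, that has a Whitney stratification with $\{0\}\times\Delta$ as a stratum.
\end{enumerate}
\end{corollary}

\begin{proof}
In case (i), join the biholomorphism to the identity by a smooth path of biholomorphisms fixing $0$. Transport along it a Whitney stratification that has $\{0\}$ as a stratum. In case (ii), the strata are submersive over $\Delta$ near $\{0\}\times\Delta$, by Whitney's condition (a). In both cases we obtain a regular family, and the flow of Proposition~\ref{prop:isotopy} fixes the origin.
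\end{proof}

\section{Holomorphic discs on families of tori}\label{sec:discs}

\subsection{Preliminaries}

Let $\DD$ be the closed unit disc, let $\TT^N=(\partial\DD)^N$, and let $\beta\in H_1(\TT^N)$ be the class of the first circle. Let $Y$ be a compact connected oriented manifold with boundary, $\cE\to Y$ a Hermitian vector bundle of rank $N$, and $\cL\to Y$ a principal $\TT^N$-bundle. Suppose that $\cL$ is smoothly embedded in $\cE$ over $Y$, and that for some $a>0$ the following conditions hold.
\begin{enumerate}[label=(T\arabic*)]
\item\label{T1} Each fiber $L_\eta\subset\cE_\eta$ is Lagrangian, and $\lambda$ has period $\pi a^2$ on each of its $N$ basic circles.
\item\label{T2} For some $\eta$, the embedding is the restriction to the Clifford torus $a\TT^N$ of a symplectic embedding of a round ball containing that torus.
\end{enumerate}
Each $L_\eta$ is then monotone, and $\beta$ has Maslov index two.

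Let $J_0$ be the standard complex structure on the fibers of $\cE$. We consider smooth families $J=(J_\eta)$ of $\omega$-compatible almost complex structures that agree with $J_0$ outside a fixed large compact set. Define $\cU_J$ to be the space of triples $(\eta,u,z)$ modulo $\operatorname{Aut}(\DD)$, where $\eta\in Y$, the map $u:(\DD,\partial\DD)\to(\cE_\eta,L_\eta)$ is a $J_\eta$-holomorphic disc with boundary class $\beta$, and $z\in\DD$. Put $\ev(\eta,u,z)=u(z)$. Let $\partial_1\cU_J$ be the part where $z\in\partial\DD$, and $\partial_2\cU_J$ the part where $\eta\in\partial Y$.

The next statement is the standard count of Maslov index two discs \cite{EP97}, with parameters. See \cite{Aur15} for an exposition.

\begin{proposition}\label{prop:discs}
\begin{enumerate}[label=(\roman*)]
\item If $J_i\to J_0$ in $C^\infty$, then every sequence of points of $\cU_{J_i}$ has a subsequence that converges in $C^\infty$, after reparametrization, to a point of $\cU_{J_0}$.
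\item If $J$ is close enough to $J_0$, then $\dist(u(z),L_\eta)<2a$ for all $(\eta,u,z)\in\cU_J$.
\item For generic $J$, the space $\cU_J$ is a compact oriented manifold with corners of dimension $\dim Y+N+1$. Its boundary is $\partial_1\cU_J\cup\partial_2\cU_J$, and $\ev:\partial_1\cU_J\to\cL$ has degree $\pm1$.
\end{enumerate}
\end{proposition}

\begin{proof}
By \ref{T1}, our discs have area $\pi a^2$, which is the smallest positive area of a disc with boundary on $L_\eta$. They stay in a fixed compact set by the maximum principle, and there are no nonconstant holomorphic spheres. So Gromov compactness \cite{Gro85,Fra08} applies without bubbling. This gives (i) and the compactness in (iii).

By Lelong's inequality, a nonconstant $J_0$-holomorphic disc that passes through a point at distance $r$ from its boundary has area at least $\pi r^2$. Hence $\dist(u(z),L_\eta)\leq a$ on $\cU_{J_0}$, and (ii) follows from (i).

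By Lazzarini's theorem \cite{Laz11}, the class of a nonconstant disc that is not simple is a sum of at least two classes of nonconstant holomorphic discs. Our discs have minimal area, so they are simple. For generic $J$, the usual transversality argument \cite[Ch.~3]{MS12} then shows that the unparametrized discs form a manifold of dimension $\dim Y+N-1$, with boundary the part over $\partial Y$. The space $\cU_J$ is a $\DD$-bundle over this manifold. The torus action trivializes the tangent bundles $TL_\eta$, and this orients the moduli space \cite[Ch.~8]{FOOO09}.

The degree in (iii) is the signed number of discs in the class $\beta$ through a generic point of one torus. By the same compactness and transversality, this number does not depend on the generic almost complex structure, and it is constant along Lagrangian isotopies with constant periods. A symplectic embedding of a round ball is symplectically isotopic to the inclusion. So by \ref{T2} it is enough to compute the number for $a\TT^N$ and $J_0$. There the discs are $z\mapsto(az,c)$ with $c\in a\TT^{N-1}$. They are regular \cite{Cho04}, and exactly one passes through each point.
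\end{proof}

\subsection{Comparing the discs with solid tori}

Let $\cQ=\cL\times_{\TT^N}(\DD\times\TT^{N-1})$ be the bundle obtained by filling in the first circle. Its boundary is the union of $\cL$ and the part over $\partial Y$.

\begin{lemma}\label{lem:poisson}
For generic $J$ there is a continuous map $\Pi:(\cU_J,\partial\cU_J)\to(\cQ,\partial\cQ)$ over $Y$ that equals $\ev$ on $\partial_1\cU_J$. The pullback
\[
\Pi^*:H^\bullet(\cQ,\partial\cQ;\Lambda)\to H^\bullet(\cU_J,\partial\cU_J;\Lambda)
\]
is injective for every $\Lambda$.
\end{lemma}

\begin{proof}
Given $(\eta,u,z)$, choose a base point of $L_\eta$ and write the boundary loop of $u$ as a map $(x,t):\partial\DD\to\TT^1\times\TT^{N-1}$. The loop $t$ is null-homotopic, so it lifts to $\RR^{N-1}$. Extend $x$ and this lift harmonically over $\DD$, evaluate at $z$, and project to $\DD\times\TT^{N-1}$. This construction commutes with $\operatorname{Aut}(\DD)$ and with translations of $\TT^N$, and it is continuous in all the data. It defines $\Pi$.

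The two spaces are compact oriented manifolds of the same dimension, and $\cQ$ is connected. The degree of $\Pi$ can be computed on the boundary, at a point of $\cL$ lying over the interior of $Y$. By Proposition~\ref{prop:discs} it is $\pm1$. Thus $\Pi_*(\Pi^*\alpha\frown[\cU_J])=\pm\,\alpha\frown[\cQ]$, and injectivity follows from Lefschetz duality.
\end{proof}

\section{Invariance of the multiplicity}\label{sec:multiplicity}

\subsection{Preliminaries}

Let $f,g,\varphi,Z$ be as in Definition~\ref{def:equivalence}, and let $m=\mult f$. Write $f=f_1\cdots f_k$ as a product of irreducible germs. Fix a small ball $U$ around the origin on which $\varphi$ and the $f_i$ are defined, and in which each $V(f_i)$ is irreducible. Put $V=V(f)\cap U$ and $V'=V(g)\cap\varphi(U)=\varphi(V)$.

\begin{lemma}\label{lem:signs}
There are signs $e_i\in\{\pm1\}$ and a continuous function $\ell_0:U\setminus V\to\CC$ such that $g\circ\varphi=\exp(\ell_0)\prod_if_i^{e_i}$.
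\end{lemma}

\begin{proof}
The group $H_1(U\setminus V)$ is generated by meridians of the $V(f_i)$. So it suffices to show that $g\circ\varphi$ winds $\pm1$ times along each meridian. The singular loci of $V$ and $V'$ are closed and nowhere dense in them. Hence there is a point $q\in V(f_i)$ such that $V$ is smooth at $q$ and $V'$ is smooth at $\varphi(q)$. Take a neighborhood $O$ of $q$ for which $H_1(O\setminus V)$ is generated by the meridian. The set $\varphi(O)\setminus V'$ contains a loop along which $g$ winds once. The winding number of $g\circ\varphi$ along the meridian therefore divides $1$.
\end{proof}

Set $d=\sum_ie_i\mult f_i$. Then $d\leq m$, with equality only if all the $e_i$ are equal to $1$.

Fix a closed connected oriented manifold $P$ and a smooth map $P\to M_f$. For Theorem~\ref{thm:A} one can take $P$ to be a point. Let $\widetilde P\to P$ be the pullback of the covering $F_f\to M_f$, and let $v:\widetilde P\to F_f$ be the resulting equivariant map.

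Put $N=n+1$. We write points of $\CC^N$ as $(x,y)\in\CC\times\CC^n$ and set $\pr(x,y)=y$. The open ball of radius $r$ around the origin of $\CC^N$ is denoted by $B(r)$. Let $\epsilon\in\mu_m$ act on $\CC^N$ by $(x,y)\mapsto(\epsilon^{-1}x,y)$. Then the product $xv(p)$ is invariant, and the map $\id\times\varphi$ is equivariant. All the flows below are chosen equivariant.

\subsection{Flattening the hypersurface}

Since $\init(f)(v(p))=1$ and $\widetilde P$ is compact, there are $K\geq1$ and $R_0>0$ with the following property. If $|y|\leq R_0$ and $|t|\leq KR_0$, then $y+tv(p)\in U$, and
\begin{equation}\label{eq:weierstrass}
\big|t^{-m}f(y+tv(p))-1\big|<\tfrac12\qquad\text{whenever } t\neq0\text{ and } |t|\geq K|y|.
\end{equation}
Choose a Whitney stratification of $V$ in which $Z$ and $\{0\}$ are unions of strata. Stratify $\CC\times V$ by the products of these strata with $\CC$, and make the origin a separate stratum. For $c\in\RR$, the set
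\[
V_{p,c}=\{(x,y)\mid y+cxv(p)\in V\}
\]
is the image of $\CC\times V$ under a linear shear. These sets form a regular family in the open set where $y+cxv(p)\in U$. As $c\to\infty$, their parts near the origin approach the hyperplane $x=0$. We follow this degeneration in two steps. Set
\[
C=4^{N+1},\qquad s_0=\frac1{30CK}.
\]

\emph{First step.} Let $\Theta'_p$ be the flow of Proposition~\ref{prop:isotopy} from $c=1/s_0$ to $c=0$. It fixes the origin. So there is $R>0$ such that all the $\Theta'_p$ are defined on $B(4R)$, and we may assume that
\begin{equation}\label{eq:R}
4R\leq KR_0s_0=\frac{R_0}{30C}.
\end{equation}
The maps $\Phi_p=(\id\times\varphi)\circ\Theta'_p:B(4R)\to\CC^N$ form a continuous family of open embeddings that fix the origin. By compactness there is $\delta>0$ such that, for all $p$ and all $z\in\overline B(3R)$,
\begin{equation}\label{eq:delta}
|z'-\Phi_p(z)|<\delta\quad\Longrightarrow\quad z'\in\Phi_p(B(4R))\ \text{ and }\ |\Phi_p^{-1}(z')-z|<R/10.
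\end{equation}

\emph{Second step.} For $s>0$ define
\[
A_{p,s}=V_{p,1/s}\cap\{|y|<3R,\ |x|\leq KR_0s\}.
\]
By \eqref{eq:weierstrass}, we have $|x|\leq Ks|y|<KR_0s$ on $A_{p,s}$. So these sets are open in $V_{p,1/s}$ and closed in the slab $\{|y|<3R\}$, where they form a regular family. The field $\partial_s+(x/s,0)$ is tangent to its strata, and $|x/s|\leq3KR$ on $A_{p,s}$. Proposition~\ref{prop:isotopy} therefore gives a flow with speed at most $3CKR$. For $0<\sigma\leq s\leq s_0$, the flow map $\Theta''_{p,\sigma,s}$ from time $\sigma$ to time $s$ is defined on $\overline B(2R)$. It fixes the origin and satisfies
\begin{equation}\label{eq:speed}
|\Theta''_{p,\sigma,s}(z)-z|\leq3CKRs\leq R/10.
\end{equation}
What matters is that neither \eqref{eq:delta} nor \eqref{eq:speed} depends on $\sigma$.

\subsection{A family of Lagrangian tori}

Fix $p_*\in\widetilde P$. Since $Z$ has codimension at least two, the compact set
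\[
Z^\dagger=\{y\mid |y|\leq R_0,\ y+tv(p_*)\in Z\text{ for some }|t|\leq KR_0\}
\]
has measure zero. Choose $y_*\notin Z^\dagger$ with $|y_*|<R$. Now choose $\sigma\in(0,s_0)$ so small that $a=3KR\sigma$ satisfies
\[
a\sqrt N\leq R/20,\qquad 3a<\delta,\qquad \pr(B_*)\cap Z^\dagger=\varnothing,
\]
where $B_*$ is the closed ball of radius $2a\sqrt N$ around $(0,y_*)$. Put
\[
\Theta''_p=\Theta''_{p,\sigma,s_0},\qquad\Theta_p=\Theta'_p\circ\Theta''_p,\qquad W=\{|x|=a,\ |y|\leq3R/2\}.
\]
Both $W$ and $B_*$ lie in $B(2R)$. The set $W$ misses $A_{p,\sigma}$, because $|x|<a$ on the latter. By \eqref{eq:R}, the sets $A_{p,s_0}$ and $V_{p,1/s_0}$ agree in $B(3R)$. As the flows preserve strata, $\Theta_p(W)$ misses $\CC\times V$ and $\Theta_{p_*}(B_*)$ misses $\CC\times Z$.

\begin{lemma}\label{lem:winding}
The function $g\circ\varphi\circ\pr\circ\Theta_p$ on $\widetilde P\times W$ winds $d$ times along each circle $|x|=a$. If $d=m$, then its quotient by $x^m$ has a continuous $\mu_m$-invariant logarithm.
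\end{lemma}

\begin{proof}
Follow a point of $W$ along the two flows, and at each time apply the map $(x,y)\mapsto y+cxv(p)$, where $c=1/s$ during the flow $\Theta''$. During that flow we have $|x|\leq3(C+1)KRs\leq KR_0s$, by \eqref{eq:R} and \eqref{eq:speed}. So this defines a homotopy through invariant maps $\widetilde P\times W\to U\setminus V$, from $y+xv(p)/\sigma$ to $\pr\circ\Theta_p$. By \eqref{eq:weierstrass} we can also shrink $y$ to $0$.

It is therefore enough to treat the function $g(\varphi(tv(p)))$ on the circle $|t|=3KR$. Inside this circle $f_i(tv(p))$ vanishes only at $t=0$, with order $\mult f_i$. Both claims now follow from Lemma~\ref{lem:signs} and \eqref{eq:weierstrass}.
\end{proof}

Only now do we pass to smooth maps. By Proposition~\ref{prop:isotopy}, we can approximate $\Theta_p$ uniformly on $\overline B(2R)$ by a smooth equivariant family of symplectic embeddings $\theta_p$. The sets $\pr(\Theta_p(W))$ and $\pr(\Theta_{p_*}(B_*))$ lie in the interior of a single compact subset of $U\setminus Z$. On that subset we approximate $\varphi$ by a symplectic embedding $\psi$. If the approximations are good enough, then
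\[
\Psi_p=(\id\times\psi)\circ\theta_p
\]
is a symplectic embedding of a neighborhood of $W$, and of $W\cup B_*$ when $p=p_*$. On $W$ it is as close as we like to $\Phi_p\circ\Theta''_p$. We may thus assume the following for all $p$ and all $z\in W$.
\begin{enumerate}[label=(A\arabic*)]
\item\label{A1} $|\Psi_p(z)-\Phi_p(\Theta''_p(z))|<a$.
\item\label{A2} The segment between these two points lies in $\CC\times(\varphi(U)\setminus V')$.
\item\label{A3} $|\Phi_p^{-1}(\Psi_p(z))-\Theta''_p(z)|<|\Theta''_p(z)|$.
\end{enumerate}
By \ref{A2}, Lemma~\ref{lem:winding} also holds for the function $g\circ\pr\circ\Psi_p$.

Let $B'\subset\CC^n$ be the closed ball of radius $R$, and let $Y=P\times B'$. Let $\cE$ be the vector bundle $(\widetilde P\times\CC^N)/\mu_m$ over $P$, and use the same name for its pullback to $Y$. Put
\[
\cL=(\widetilde P\times B'\times\TT^1\times\TT^n)/\mu_m,\qquad\cQ=(\widetilde P\times B'\times\DD\times\TT^n)/\mu_m,
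\]
and define a map $j:\cQ\to\cE$ over $P$ by
\[
j(p,y,x,t)=(ax,\,y+at).
\]
The families $\Phi_p$, $\Theta''_p$ and $\Psi_p$ define fiberwise maps $\Phi$, $\Theta''$ and $\Psi$ on subsets of $\cE$. We embed $\cL$ in $\cE$ by $\Psi\circ j$. The resulting tori miss $\CC\times V'$, and in particular they miss the origin.

\begin{lemma}
This family of tori satisfies \ref{T1} and \ref{T2}.
\end{lemma}

\begin{proof}
The tori are Lagrangian, and \ref{T2} holds at $(p_*,y_*)$ because $\Psi_{p_*}$ is defined on $B_*$. For the periods, write
\[
\Psi_p^*\lambda-\lambda=\theta_p^*\big((\id\times\psi)^*\lambda-\lambda\big)+(\theta_p^*\lambda-\lambda).
\]
The second term is a closed form on a ball, so it is exact. The first is the pullback of one fixed closed form, so its periods are constant over the connected space $Y$. They vanish at $(p_*,y_*)$, where the form extends over $B_*$. Hence every torus has the periods of $a\TT^N$.
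\end{proof}

\subsection{Discs through the origin}\label{subsec:origin}

Let $\cZ_J\subset\cU_J$ be the set of triples $(\eta,u,z)$ with $u(z)=0$.

\begin{theorem}\label{thm:discs-origin}
Let $J$ be generic and close to $J_0$. For every open set $\cO\subset\cU_J$ containing $\cZ_J$, and for every $\Lambda$, the pullback $H^\bullet(P;\Lambda)\to H^\bullet(\cO;\Lambda)$ is injective. In particular, $\cZ_J$ is nonempty.
\end{theorem}

\begin{proof}
Let $(\eta,u,z)\in\cU_J$, with $\eta$ represented by $(p,y)$. By Proposition~\ref{prop:discs}(ii) and \ref{A1}, there is a point $w$ of the torus $(0,y)+a\TT^N$ such that
\[
|u(z)-\Phi_p(\Theta''_p(w))|<3a<\delta.
\]
By \eqref{eq:delta}, the map $G=\Phi^{-1}\circ\ev:\cU_J\to\cE$ is well defined. It is continuous, and its zero set is $\cZ_J$. We compare it with
\[
G'=\Theta''\circ j\circ\Pi:\cU_J\to\cE.
\]
From \eqref{eq:delta}, \eqref{eq:speed} and $a\sqrt N\leq R/20$ we get
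\[
|G-(0,y)|\leq \tfrac R{10}+\tfrac R{10}+\tfrac R{20},\qquad|G'-(0,y)|\leq \tfrac R{10}+\tfrac R{20}.
\]

On $\partial_2\cU_J$ we have $|y|=R$, so the values of $G$ and $G'$ lie in a common ball that does not contain the origin. On $\partial_1\cU_J$ we have $G=\Phi^{-1}\circ\Psi\circ j\circ\Pi$, so $|G-G'|<|G'|$ by \ref{A3}. Hence the linear homotopy from $G$ to $G'$ has no zeros on $\partial\cU_J$.

Next, $j$ has no zeros on $\partial\cQ$, and the maps $\Theta''_{p,\sigma,s}$ are injective and fix the origin. Letting $s$ go from $s_0$ to $\sigma$, we obtain a homotopy from $G'$ to $j\circ\Pi$ with no zeros on $\partial\cU_J$. If $\tau$ denotes the Thom class of $\cE$, we conclude that
\[
G^*\tau=\Pi^*j^*\tau\qquad\text{in } H^{2N}(\cU_J,\partial\cU_J;\Lambda).
\]

The space $\cQ$ is a bundle over $P\times\TT^n$ with fiber the $2N$-ball $\DD\times B'$. On each fiber, $j$ is an affine embedding whose image has the origin in its interior. So $j^*\tau$ is a Thom class for this bundle, and $\alpha\mapsto\alpha\smile j^*\tau$ is injective on $H^\bullet(P;\Lambda)$. By Lemma~\ref{lem:poisson}, the map $\alpha\mapsto\alpha\smile G^*\tau$ is injective as well.

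Finally, $G^*\tau$ comes from the group $H^{2N}(\cU_J,\cU_J\setminus\cZ_J;\Lambda)$, which equals $H^{2N}(\cO,\cO\setminus\cZ_J;\Lambda)$ by excision. If $\alpha$ vanishes on $\cO$, then $\alpha\smile G^*\tau=0$, and so $\alpha=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Apply Theorem~\ref{thm:discs-origin} to a sequence $J_i\to J_0$ and use Proposition~\ref{prop:discs}(i). We obtain a disc $u:\DD\to\CC^N$, holomorphic for the standard complex structure, that passes through the origin and has boundary in the class $\beta$ on one of our tori. By \eqref{eq:delta}, its image lies in $\CC\times\varphi(U)$.

The holomorphic function $g\circ\pr\circ u$ has no zeros on $\partial\DD$, and by Lemma~\ref{lem:winding} it winds $d$ times there. So it has exactly $d$ zeros. At a point that $u$ sends to the origin, it vanishes to order at least $\mult g$. Therefore
\[
\mult g\leq d\leq\mult f.
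\]
The same argument applied to $\varphi^{-1}$ gives the opposite inequality.
\end{proof}

\section{The first contact locus}\label{sec:first}

We keep the notation of Section~\ref{sec:multiplicity}. We now know that $d=m=\mult g$. So the discs through the origin have contact order exactly $m$ with $g$, and their derivatives give points of $F_g$ after rescaling. We need to do the rescaling equivariantly. For $\cO\subset\cU_J$, let $\widetilde\cO\to\cO$ be the pullback of $\widetilde P\to P$.

\begin{proposition}\label{prop:equivariant}
If $J$ is generic and close enough to $J_0$, then there are an open neighborhood $\cO$ of $\cZ_J$ and a continuous $\mu_m$-equivariant map $\widetilde\cO\to F_g$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:winding} and \ref{A2}, there is a continuous function $\ell$ on $\cL$ such that
\begin{equation}\label{eq:log}
g\big(\pr(\Psi_p(ax,y+at))\big)=x^me^{\ell}.
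\end{equation}
Take a point of $\widetilde\cU_J$ whose marked point is interior, and parametrize its disc $u$ so that the marked point is $0$. The torus coordinate $x$ of $u(e^{i\vartheta})$ has the form $e^{i\vartheta+i\alpha(\vartheta)}$, where $\alpha$ is periodic and unique up to adding an element of $2\pi\ZZ$. Let $\bar\alpha$ and $\bar\ell$ be the averages over $\vartheta$ of $\alpha$ and of $\ell(u(e^{i\vartheta}))$. Define
\[
D(u)=e^{-i\bar\alpha-\bar\ell/m}\,\frac{\partial(\pr\circ u)}{\partial z}(0)\in\CC^n.
\]
Replacing $u(z)$ by $u(e^{ic}z)$ multiplies the derivative by $e^{ic}$ and adds $c$ to $\bar\alpha$. So $D$ is well defined and continuous. An element $\epsilon\in\mu_m$ leaves $\pr\circ u$ and $\ell$ unchanged and multiplies $x$ by $\epsilon^{-1}$. Hence it multiplies $D$ by $\epsilon$.

Suppose that $u$ is $J_0$-holomorphic and $u(0)=0$. Then $g(\pr(u(z)))=z^mH(z)$, where $H$ is holomorphic and has no zeros. By \eqref{eq:log} we have $H=e^{im\alpha+\ell}$ on the boundary. The mean value property of $\log H$ gives
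\[
\init(g)\big((\pr\circ u)'(0)\big)=H(0)=e^{im\bar\alpha+\bar\ell},
\]
which says that $\init(g)(D(u))=1$.

By Proposition~\ref{prop:discs}(i), points of $\cZ_J$ accumulate only at such discs as $J\to J_0$. The marked points stay in the interior in the limit, because the tori miss the origin. So for $J$ close to $J_0$, the function $\init(g)\circ D$ has positive real part on $\cZ_J$, and therefore on a neighborhood $\cO$. The required map is $D$ divided by the principal $m$-th root of this function.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
The affine variety $M_f$ deformation retracts onto a compact connected submanifold $M_0$ of codimension zero, with boundary. Let $P$ be the double of $M_0$, and let $P\to M_f$ be a smooth approximation of the folding map. This map has a section up to homotopy, so it is injective on cohomology.

Let $\alpha\in\Ind(g;\Lambda)$. By Proposition~\ref{prop:equivariant}, the covering $\widetilde\cO\to\cO$ is pulled back from $F_g\to M_g$, so $\alpha$ vanishes on $\cO$. By Theorem~\ref{thm:discs-origin} it vanishes on $P$, and hence on $M_f$. Thus $\Ind(g;\Lambda)\subset\Ind(f;\Lambda)$, and equality follows by symmetry.

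For (i), take $\Lambda=\ZZ/m$. The degree one part of the index consists of the homomorphisms $\mu_m\to\ZZ/m$ that vanish on the monodromy group of $F_f\to M_f$. Their number is the index of that group in $\mu_m$, which is the number of components of $F_f$.

For (ii), both coranks equal $n$ if $m\geq3$. If $m=2$ and the Hessian of $f$ has rank $r$, then $F_f$ is equivariantly homotopy equivalent to $S^{r-1}$ with the antipodal action. So $\Ind(f;\ZZ/2)$ is the ideal $(w^r)$ of $H^\bullet(B\mu_2;\ZZ/2)=(\ZZ/2)[w]$, and it determines $r$.
\end{proof}

\section{Embedded contact links}\label{sec:links}

We finish by comparing Definition~\ref{def:equivalence} with McLean's hypothesis. If an analytic germ $A\subset(\CC^n,0)$ is smooth away from the origin, then its link $L_A$ is a contact submanifold of a small sphere $S$.

\begin{proposition}\label{prop:links}
Let $A$ and $A'$ be two such germs. Suppose that a coorientation preserving contactomorphism of $S$ sends $L_A$ onto $L_{A'}$. Then there is a germ of homeomorphism of $(\CC^n,0)$ that sends $A$ onto $A'$ and is a symplectomorphism away from the origin.
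\end{proposition}

\begin{proof}
By Whitney's lemma, the component of the radial field $z/2$ normal to $A$ is $o(|z|)$. Let $\nu$ be minus this component. On a small punctured ball, Lemma~\ref{lem:extension} gives a function $\kappa$ that vanishes on $A$, with $|X_\kappa|\leq|z|/4$ and with $z/2+X_\kappa$ tangent to $A$.

For $t\in[0,1]$, the Liouville field of $\lambda_t=\lambda+t\,d\kappa$ is $z/2+tX_\kappa$. The derivative of $\log|z|$ along it lies between $1/4$ and $3/4$. So each $\lambda_t$ defines a contact structure $\xi_t$ on $S$. Moreover, the backward flow for $t=1$ identifies the punctured ball with the negative half of the symplectization of $(S,\xi_1)$, and it identifies $A\setminus\{0\}$ with the cylinder over $L_A$.

All the forms $\lambda_t$ have the same restriction to $L_A$. By Gray stability and the isotopy extension theorem for contact submanifolds \cite[Thms.~2.2.2 and 2.6.12]{Gei08}, the triples $(S,\xi_1,L_A)$ and $(S,\xi_0,L_A)$ are contactomorphic. The same holds for $A'$. The given contactomorphism thus induces an isomorphism of the two symplectizations. Near their negative ends this is a symplectomorphism of punctured neighborhoods of the origin that sends $A$ to $A'$, and it extends by $0\mapsto0$ to a homeomorphism.
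\end{proof}

Taking $Z=\{0\}$ in Theorem~\ref{thm:A}, we recover McLean's theorem on the multiplicity. If the contactomorphism reverses the coorientation, we first compose it with complex conjugation, which does not change multiplicities.

\begin{example}\label{ex:cusp}
Theorem~\ref{thm:A} does not extend to higher codimension. Consider the cusp $A=\{(t^2,t^3,0)\}\subset\CC^3$, whose link is given by $|t|=r$ for some small $r$. For $s\in[0,1]$, the loop
\[
\vartheta\mapsto\big((1-s)r^2e^{2i\vartheta},\ (1-s)r^3e^{3i\vartheta},\ se^{i\vartheta}\big)
\]
is embedded and has constant norm, and $\lambda$ is positive on its tangent vectors. After rescaling into $S$, these loops form an isotopy of transverse knots from $L_A$ to the link of a line. It extends to a contact isotopy of $S$ \cite[Thm.~2.6.12]{Gei08}. By Proposition~\ref{prop:links}, a homeomorphism that is symplectic away from the origin sends the cusp, of multiplicity two, onto a line.
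\end{example}

\end{document}
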